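\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{microtype}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cit}[theorem]{Citation}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Cantor}{\mathfrak{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\mm}{\mathsf{m}}
\DeclareMathOperator{\F}{F}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Symfin}{Sym_{fin}}
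\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\id}{id}
\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}

\begin{document}

\title{Higher finiteness properties of twisted Brin--Thompson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a group $G$ acting on a set $S$, we determine when the twisted Brin--Thompson group $SV_G$ is of type $\F_n$, and when it is of type $\FP_n$ over a given commutative ring. It is of type $\F_n$ exactly when $G$ is of type $\F_n$, there are finitely many orbits on $S^n$, and stabilizers of $k$-element subsets are of type $\FP_{n-k}$ for $0<k<n$. This settles a conjecture of Belk and Zaremsky. Their condition, which asks for stabilizers of type $\F_{n-k}$, is sufficient for all $n$, and we show by example that it is not necessary for any $n\ge3$. As an application, we prove that every countable group embeds in a simple group of type $\FP_\infty$.
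\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

To a faithful action of a group $G$ on a set $S$, Belk and Zaremsky \cite{BZ} associate the twisted Brin--Thompson group $SV_G$. It contains $G$ and is simple \cite[Theorem~3.4]{BZ}, so it is useful to know how its finiteness properties depend on the action. They characterized finite generation, and Zaremsky \cite[Theorem~A]{Zar} characterized finite presentability. The answers are the cases $n=1,2$ of the following condition, in which $G_T$ is the pointwise stabilizer of $T$, and $G_\emptyset=G$.

\begin{quote}
\textbf{[A$_n$]:} There are finitely many $G$-orbits on $S^n$, and $G_T$ is of type $\F_{n-|T|}$ for every $T\subseteq S$ with $0\le|T|<n$.
\end{quote}

Belk and Zaremsky conjectured that $SV_G$ is of type $\F_n$ if and only if the action is of type [A$_n$]; see \cite[Conjecture~H]{BZ} and its restatement in \cite[Remark~2.8]{Zar}. Fournier-Facio, Wu and Zaremsky \cite{FFWZ} extended the construction, the known results and the conjecture to non-faithful actions. They record the conjecture as open for $3\le n<\infty$, even in the faithful case. In that range the known sufficient conditions require the stabilizers to be of type $\F_n$; see \cite[Theorem~D]{BZ} and \cite[Section~1.2]{FFWZ}.

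We characterize type $\F_n$ for every $n$ and every action. The right condition on stabilizers turns out to be homological. Throughout, $R$ is a non-zero commutative ring, and $\FP_n$ means $\FP_n(\Z)$.

\begin{quote}
\textbf{[HA$_n$] over $R$:} There are finitely many $G$-orbits on $S^n$, and $G_T$ is of type $\FP_{n-|T|}(R)$ for every $T\subseteq S$ with $0\le|T|<n$.
\end{quote}

\begin{main}\label{thm:main}
Let $G$ be a group acting, not necessarily faithfully, on a non-empty set $S$.
\begin{enumerate}
\item For $n\ge1$, the group $SV_G$ is of type $\FP_n(R)$ if and only if the action is of type \textup{[HA$_n$]} over $R$.
\item For $n\ge2$, the group $SV_G$ is of type $\F_n$ if and only if $G$ is finitely presented and the action is of type \textup{[HA$_n$]} over $\Z$.
\end{enumerate}
In particular, if the action is of type \textup{[A$_n$]} then $SV_G$ is of type $\F_n$.
\end{main}

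The faithful $n=2$ case of (ii) is the main theorem of \cite{Zar}, which we reprove along the way. The last sentence is the ``if'' direction of the conjecture. The ``only if'' direction is false.

\begin{main}\label{thm:example}
There is a group $G$ of type $\F_\infty$ with a faithful, highly transitive action on a countably infinite set $S$, such that for every non-empty finite $T\subseteq S$ the group $G_T$ is of type $\FP_\infty$ and not finitely presented. Hence $SV_G$ is of type $\F_\infty$, although the action is not of type \textup{[A$_n$]} for any $n\ge3$.
\end{main}

The ``only if'' direction is asserted in \cite[Remark~2.8]{Zar}, and for $n=\infty$ in \cite[Theorem~4.1(iii)]{FFWZ}. Theorem~\ref{thm:example} shows that these two statements need to be amended. The argument in \cite{Zar} does show that $\Z\wr_SG$ inherits type $\F_n$ from $SV_G$, but this only forces homological finiteness of the stabilizers of non-empty sets. The results on finite generation and finite presentability in those papers are unaffected.

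\medskip

The main application in \cite{Zar} is to the Boone--Higman conjecture. That conjecture has since been proved by OpenAI, who show that every finitely generated group with solvable word problem embeds in a simple group of type $\F_\infty$ \cite{OAI}. We obtain a homological counterpart, with no hypothesis beyond the necessary one of countability.

\begin{main}\label{thm:embed}
Every countable group embeds in a simple twisted Brin--Thompson group of type $\FP_\infty$.
\end{main}

It follows that there are continuum many simple groups of type $\FP_\infty$, and that such groups can have unsolvable word problem. Without simplicity, embeddings of countable groups were obtained by Leary \cite{Leary} for type $\FP_2$, and by Bartholdi and Mikhailov \cite[Theorem~D]{BM} for type $\FP_\infty$. Simple groups of type $\FP_\infty$ that are not finitely presented were constructed by Llosa Isenrich, Schesler and Wu \cite{LISW}. Our proof of Theorem~\ref{thm:embed} combines Theorem~\ref{thm:main} with the ascending HNN method of \cite{OAI}.

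The key to Theorem~\ref{thm:main} is to assemble the usual poset for $SV_G$ from whole intervals rather than from simplices. Up to homotopy, each interval contributes either nothing or a single $d$-cell, and in the latter case its stabilizer involves at most $d$ points of $S$. Proposition~\ref{prop:criterion} turns this into finiteness properties. It plays the role that \cite[Proposition~3.1]{Zar} plays in dimension two.

\medskip

Section~\ref{sec:background} contains background. Section~\ref{sec:qr} proves the ``only if'' directions of Theorem~\ref{thm:main}. The general criterion is in Section~\ref{sec:criterion}, and Section~\ref{sec:stein} uses it to prove the ``if'' directions. Theorems~\ref{thm:example} and~\ref{thm:embed} are proved in Sections~\ref{sec:example} and~\ref{sec:bh}, which are independent of each other.

%-------------------------------------------------
\section{Twisted Brin--Thompson groups and finiteness properties}\label{sec:background}

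\subsection{Groups and groupoids}

Let $\Cantor=\{0,1\}^\N$. Let $\psi\colon S\to\{0,1\}^*$ be a function whose value is the empty word at all but finitely many points. Define $h_\psi\colon\Cantor^S\to\Cantor^S$ by $h_\psi(\kappa)(s)=\psi(s)\kappa(s)$. Its image $B(\psi)$ is a \emph{brick}. Appending $0$ or $1$ to $\psi(s)$ gives the two \emph{halves} of $B(\psi)$ in the direction $s$. For $\gamma\in G$ put $\tau_\gamma(\kappa)(s)=\kappa(\gamma^{-1}s)$. Then
\begin{equation}\label{eq:twist}
h_\varphi h_\psi=h_{\varphi\psi}\qquad\text{and}\qquad \tau_\gamma h_\psi=h_{\gamma.\psi}\tau_\gamma,
\end{equation}
where $\varphi\psi$ is the pointwise concatenation and $(\gamma.\psi)(s)=\psi(\gamma^{-1}s)$. Write $\Cantor^S(m)$ for a disjoint union of $m$ copies of $\Cantor^S$, called \emph{cubes}.

\begin{definition}[Twisted Brin--Thompson group(oid)]
An element of $S\mathcal V_G$ of \emph{corank} $m$ and \emph{rank} $r$ is a homeomorphism $h\colon\Cantor^S(m)\to\Cantor^S(r)$ together with a \emph{label} $\ell_h\colon\Cantor^S(m)\to G$, subject to the following condition. The domain has a finite partition into bricks $B(\varphi)$, on each of which $\ell_h$ is a constant $\gamma$ and $h$ is a \emph{twist} $h_\psi\tau_\gamma h_\varphi^{-1}$ onto a brick $B(\psi)$. Labels compose by $\ell_{hg}(\kappa)=\ell_h(g\kappa)\ell_g(\kappa)$. The group $SV_G$ consists of the elements of rank and corank $1$.
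\end{definition}

For faithful actions the homeomorphism determines the label, and this is the group of \cite{BZ}. In general it is the group of \cite{FFWZ}, whose representative quadruples record exactly these data. We embed $G$ in $SV_G$ by sending $\gamma$ to $\tau_\gamma$ with constant label $\gamma$. More generally, the elements that permute the cubes of $\Cantor^S(m)$, with a single twist on each, form a group $\cG(m)\cong G^m\rtimes\Sigma_m$.

\subsection{Homological finiteness}

Recall that type $\FP_1(R)$ is equivalent to finite generation, and that for $n\ge2$ a group is of type $\F_n$ exactly when it is finitely presented and of type $\FP_n$. See \cite[Chapter~VIII]{BrownBook} for background.

Let $\Gamma$ be a group and $C$ a non-negative chain complex of $R\Gamma$-modules. For a set $I$, the coordinate projections induce natural maps on hyper-Tor,
\[
\mu_j\colon\Tor_j^{R\Gamma}\Big(\prod_IR\Gamma,\,C\Big)\longrightarrow\prod_IH_j(C).
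\]
Call $C$ \emph{$n$-finite} if, for every $I$, the map $\mu_j$ is bijective for $j<n$ and surjective for $j=n$.

\begin{cit}[Bieri--Eckmann \cite{BE}; see {\cite[Section~VIII.4]{BrownBook}}]\label{cit:BE}
A module is of type $\FP_n$ if and only if it is $n$-finite as a complex concentrated in degree $0$. In particular, a finitely generated group $\Gamma$ is of type $\FP_n(R)$ if and only if $H_j(\Gamma;\prod_IR\Gamma)=0$ for all $I$ and all $0<j<n$.
\end{cit}

\begin{lemma}\label{lem:finite}
\begin{enumerate}
\item Being $n$-finite is invariant under quasi-isomorphism, and is preserved by direct summands and extensions of complexes.
\item A complex is $n$-finite if its homology vanishes in degrees $\le n$, or if it is free and finitely generated in degrees $\le n$. A module placed in degree $d\le n$ is $n$-finite if and only if it is of type $\FP_{n-d}$.
\item Let $H\le\Gamma$, and let $M$ be a non-zero $RH$-module, free of finite rank over $R$, on which a finite index subgroup acts trivially. Then $\Ind_H^\Gamma M$ is of type $\FP_k$ if and only if $H$ is of type $\FP_k(R)$.
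\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from naturality and the five lemma. In the first case of (ii), both sides of $\mu_j$ vanish for $j\le n$. In the second, $(\prod R\Gamma)\otimes_{R\Gamma}C\to\prod C$ is an isomorphism in degrees $\le n$. The last assertion of (ii) is Citation~\ref{cit:BE}, shifted.

For (iii), induction is exact, preserves free modules, and preserves and reflects finite generation. By Schanuel's lemma it preserves and reflects type $\FP_k$. The same holds for restriction to a finite index subgroup, and over a suitable such subgroup $M$ is a finite sum of copies of $R$.
\end{proof}

For $\Gamma$ finitely generated, fix a left-invariant word metric. Let $Y_r(\Gamma)$ be the simplicial set of tuples $(g_0,\dots,g_j)$ of diameter at most $r$. Its chain modules are finitely generated and free over $R\Gamma$, and their union over $r$ is the standard resolution of $R$. Therefore
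\begin{equation}\label{eq:rips}
H_j\Big(\Gamma;\prod_IR\Gamma\Big)\cong\varinjlim_r\prod_IH_j(Y_r(\Gamma);R).
\end{equation}
The right-hand side is functorial for Lipschitz maps.

%-------------------------------------------------
\section{Quasi-retractions and wreath products}\label{sec:qr}

This section proves the necessity of the conditions in Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:necessary}
If $SV_G$ is of type $\FP_n(R)$ with $n\ge1$, then the action is of type \textup{[HA$_n$]} over $R$. If $SV_G$ is finitely presented, then so is $G$.
\end{proposition}

Let $W=\Z\wr_SG=\Z[S]\rtimes G$. The first step is the quasi-retraction of \cite[Section~2]{Zar}, where the idea is credited to Belk. We recall it to confirm that faithfulness plays no role.

\begin{lemma}\label{lem:retract}
If $SV_G$ is finitely generated then so is $W$, and there are Lipschitz maps $\zeta\colon W\to SV_G$ and $\rho\colon SV_G\to W$ with $\rho\zeta=\id_W$.
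\end{lemma}

\begin{proof}
Write $|\psi|=\sum_s|\psi(s)|\,s\in\Z[S]$. If $g\in SV_G$ equals $h_\psi\tau_\gamma h_\varphi^{-1}$ near $\kappa$, with label $\gamma$, put $\rho_\kappa(g)=(|\psi|-\gamma.|\varphi|,\gamma)$. By \eqref{eq:twist}, passing to a smaller brick replaces $\varphi$ and $\psi$ by $\varphi\chi$ and $\psi(\gamma.\chi)$, so this is well defined. Choosing bricks that match up gives $\rho_\kappa(hg)=\rho_{g\kappa}(h)\rho_\kappa(g)$. For fixed $g$ there are only finitely many values $\rho_\kappa(g)$.

Fix an element of Thompson's group $V$ with $0\xi\mapsto00\xi$ for all $\xi\in\Cantor$. Let $\zeta$ be the homomorphism that extends $G\le SV_G$ and sends $s\in\Z[S]$ to this element acting in coordinate $s$, with trivial label. The image of $\zeta$ fixes the all-zero point $\kappa_0$. So $\rho_{\kappa_0}\zeta$ is a homomorphism, and it is the identity on $S$ and on $G$.

Put $\rho(g)=\rho_{\kappa_0}(g^{-1})^{-1}$. Then $\rho\zeta=\id_W$, and $\rho(g)^{-1}\rho(ga)=\rho_{g^{-1}\kappa_0}(a^{-1})^{-1}$. As $g$ ranges over $SV_G$ and $a$ over a finite symmetric generating set, this takes finitely many values. They generate $W$ because $\rho$ is onto, and $\rho$ is Lipschitz. So is the homomorphism $\zeta$.
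\end{proof}

For $R=\Z$ the next lemma is due to Bartholdi, Cornulier and Kochloukova \cite{BCK}.

\begin{lemma}\label{lem:wreath}
If $W$ is of type $\FP_n(R)$, then the action is of type \textup{[HA$_n$]} over $R$.
\end{lemma}

\begin{proof}
The group $W$ acts on the contractible cube complex $\bigoplus_S\mathbb R$, and $A=\Z[S]$ permutes the cells freely. Let $C$ be the cellular chain complex over $R$. Let $F$ be a free $RW$-resolution of $R$ that is finitely generated in degrees $\le n$. A comparison map $F\to C$ is a homotopy equivalence over $RA$, so on coinvariants it gives a quasi-isomorphism $F_A\to C_A$ of $RG$-complexes. Thus $C_A$ is $n$-finite.

Now $C_A$ is the chain complex of a torus, and its differentials vanish. By Lemma~\ref{lem:finite}, its term of degree $k\le n$ is of type $\FP_{n-k}$. This term is a direct sum, over the orbits of $k$-element subsets $T\subseteq S$, of the modules induced from the sign representations of their setwise stabilizers. Hence there are finitely many such orbits, and each $G_T$ is of type $\FP_{n-k}(R)$. Having finitely many orbits of subsets of size at most $n$ is equivalent to having finitely many orbits on $S^n$.
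\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:necessary}]
By Lemma~\ref{lem:retract} and \eqref{eq:rips}, $H_j(W;\prod RW)$ is a retract of $H_j(SV_G;\prod R[SV_G])$. So $W$ is of type $\FP_n(R)$ by Citation~\ref{cit:BE}, and Lemma~\ref{lem:wreath} applies. Quasi-retracts of finitely presented groups are finitely presented \cite{Alonso}. So if $SV_G$ is finitely presented, then so are $W$ and its retract $G$.
\end{proof}

%-------------------------------------------------
\section{Finiteness properties from actions on posets}\label{sec:criterion}

The usual finiteness criteria ask for cocompactness, and for $j$-cell stabilizers of type $\FP_{n-j}$. Neither is available to us, since an edge of our complex can involve many points of $S$. The following criterion weighs an interval by its connectivity instead.

Topological terms applied to a poset refer to its order complex. We take $(-1)$-connected to mean non-empty and $\infty$-connected to mean contractible. For $k\le-2$, every space is $k$-connected.

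\begin{proposition}\label{prop:criterion}
Let $n\ge1$, and let $\Gamma$ act on an $(n-1)$-connected poset $P$ whose closed intervals are finite, preserving a strictly increasing function $\rk\colon P\to\{1,\dots,m\}$. Suppose each pair $v\le w$ has a $\Gamma$-invariant weight $d(v,w)\in\{0,1,\dots,\infty\}$, with $d(v,v)=0$, such that:
\begin{enumerate}
\item for $v<w$, the open interval $(v,w)$ is $(d(v,w)-3)$-connected;
\item there are finitely many orbits of pairs of weight at most $n$;
\item the stabilizer of each pair of weight $d\le n$ is of type $\FP_{n-d}(R)$.
\end{enumerate}
Then $\Gamma$ is of type $\FP_n(R)$. If moreover $n\ge2$ and the stabilizer of each element of $P$ is finitely presented, then $\Gamma$ is finitely presented.
\end{proposition}

\begin{proof}
Let $K_l\subseteq|P|$ consist of the chains whose extreme ranks differ by at most $l$. Thus $K_0$ is the vertex set and $K_m=|P|$. For $l\ge1$ we obtain $K_l$ from $K_{l-1}$ by attaching the cones $|[v,w]|$ with $\rk w-\rk v=l$. Each is attached along
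\[
\partial[v,w]=|[v,w)|\cup|(v,w]|,
\]
which is the suspension of $|(v,w)|$. Put $\partial[v,v]=\emptyset$, and let $D(v,w)$ be the integral simplicial chain complex of the pair $(|[v,w]|,\partial[v,w])$. By (i), its homology vanishes in degrees less than $d(v,w)$.

The complex $C=C_*(|P|;R)$ now has a finite filtration whose quotients are direct sums of complexes $\Ind_H^\Gamma(D(v,w)\otimes R)$. There is one summand for each orbit of pairs, and $H$ is the stabilizer of the pair. Any sum of summands of weight greater than $n$ has no homology in degrees $\le n$, so it is $n$-finite.

Consider one of the finitely many other summands, of weight $d\le n$. Let $D'\subseteq D(v,w)$ be the subcomplex that is zero below degree $d$, consists of the cycles in degree $d$, and is everything above degree $d$. The inclusion is an $H$-equivariant quasi-isomorphism of bounded complexes of free abelian groups, so it remains a quasi-isomorphism after tensoring with $R$ and inducing. Each $D'_j$ has finite rank, and a finite index subgroup of $H$ acts trivially on it, because $[v,w]$ is finite. By (iii) and Lemma~\ref{lem:finite}, each $\Ind_H^\Gamma(D'_j\otimes R)$ is of type $\FP_{n-d}$, and so is $n$-finite when placed in degree $j\ge d$. Taking extensions, the summand is $n$-finite, and hence so is $C$.

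The kernel of the augmentation $C\to R$ has no homology in degrees less than $n$. So in those degrees the augmentation identifies the maps $\mu_j$ for $C$ and for $R$. The map $\mu_n$ for $R$ has zero target. By Citation~\ref{cit:BE}, $\Gamma$ is of type $\FP_n(R)$.

For the last statement, consider the Borel constructions $Z_l=E\Gamma\times_\Gamma K_l$. We have $\pi_1(Z_m)=\Gamma$, since $P$ is simply connected. The space $Z_0$ has finitely many components, each with finitely presented fundamental group. We claim that this persists for all $Z_l$. We pass from $Z_{l-1}$ to $Z_l$ by gluing on, for each orbit of pairs, the $K(H,1)$-space $E\Gamma\times_H|[v,w]|$ along $E\Gamma\times_H\partial[v,w]$. Apply van Kampen's theorem.

If $(v,w)$ is empty then $d(v,w)\le1$, so $H$ is finitely generated. The gluing attaches a cylinder on a $K(H,1)$ by its two ends. This possibly joins two components, and adds at most one generator and finitely many relations.

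If $(v,w)$ is non-empty then $\partial[v,w]$ is finite and connected, and $\pi_1(E\Gamma\times_H\partial[v,w])$ maps onto $H$ with kernel $\pi_1(\partial[v,w])$. The gluing just kills the image of this finitely generated kernel. The kernel is trivial if $d(v,w)\ge3$, since the suspension of a connected complex is simply connected.

By (ii), only finitely many gluings have any effect, and the claim follows.
\end{proof}

%-------------------------------------------------
\section{Stein posets and their truncations}\label{sec:stein}

We apply the criterion to truncations of the poset from \cite[Section~5]{BZ}. We often use that order-preserving maps $f\le g$ are homotopic \cite[1.3]{Quillen}.

\subsection{The poset and its intervals}

A partition of $\Cantor^S(m)$ is \emph{arboreal} if it arises from the partition into cubes by successively halving blocks. Every finite partition into bricks has an arboreal refinement, namely a fine enough grid in finitely many directions.

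If $B$ and $B'$ are bricks that meet and $B'$ is halved, then $B\cap B'$ is either halved or contained in one half. By induction, \emph{the partition that an arboreal partition induces on a brick $B$ arises from $B$ by successive halvings}. In particular, common refinements of arboreal partitions are arboreal. Also, an arboreal partition that refines another one arises from it by halvings.

For $\cA$ arboreal, with its blocks put in some order, let $f_\cA\in S\mathcal V_G$ map the $i$th block $B(\psi)$ to the $i$th cube by $h_\psi^{-1}$, with trivial label. These are the multicolored forests of \cite{BZ}. Let $P$ be the set of classes $[h]=\cG(m)h$, where $h$ has corank $1$ and any rank $m$. Put $\rk[h]=m$, and declare $[h]\le[f_\cA h]$. By \eqref{eq:twist}, for $g\in\cG(m)$ the partition $g^{-1}\cA$ is arboreal and $[f_\cA gh]=[f_{g^{-1}\cA}h]$. So this is a well defined partial order. By the previous paragraph,
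\begin{equation}\label{eq:upper}
\cA\longmapsto[f_\cA h]
\end{equation}
is an isomorphism from the arboreal partitions of $\Cantor^S(m)$, ordered by refinement, onto $P_{\ge[h]}$. In particular, closed intervals are finite.

The group $SV_G$ acts by $g.[h]=[hg^{-1}]$, transitively on each rank. The stabilizer of $[h]$ is $h^{-1}\cG(m)h$, and under \eqref{eq:upper} it acts as $\cG(m)$ acts on partitions.

\begin{lemma}\label{lem:directed}
The poset $P$ is directed.
\end{lemma}

\begin{proof}
Given $[h]$, choose an arboreal partition $\cB$ of $\Cantor^S$ on whose blocks $h$ is a twist with constant label. Choose an arboreal refinement $\cA$ of $h\cB$. Then $\cA$ arises from $h\cB$ by halvings, and twists respect halving, so $h^{-1}\cA$ is arboreal. Thus $[h]\le[f_\cA h]=[f_{h^{-1}\cA}]\in P_{\ge[\id]}$. Finally, $P_{\ge[\id]}$ is directed, by taking common refinements.
\end{proof}

For a finite set $D\subseteq\{1,\dots,m\}\times S$, let $\cA_D$ be the grid that cuts the $i$th cube once in the direction $s$ for each $(i,s)\in D$.

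\begin{definition}[Weight]
Let $v=[h]$ and $w=[f_\cA h]$. Put $d(v,w)=|D|$ if $\cA=\cA_D$ for some $D$, and $d(v,w)=\infty$ otherwise.
\end{definition}

The group $\cG(m)$ permutes the $\cA_D$ through its action on $\{1,\dots,m\}\times S$. So the weight is well defined and $SV_G$-invariant. The next proof is a variant of a standard argument for Stein complexes \cite{BrownGeom,FMWZ}; compare \cite[Proposition~4.4]{Zar}.

\begin{lemma}[Intervals]\label{lem:intervals}
Let $v<w$ and $d=d(v,w)$. If $d=\infty$ then $(v,w)$ is contractible. Otherwise $(v,w)$ is homotopy equivalent to a $(d-2)$-sphere, and $\rk w-\rk v<2^d$.
\end{lemma}

\begin{proof}
Use \eqref{eq:upper}, with $w$ corresponding to $\cA$. For an arboreal partition $\cB$, let $D(\cB)$ be the set of $(i,s)$ such that $\cB$ refines $\cA_{\{(i,s)\}}$. Then $\cB$ refines $\cA_{D(\cB)}$, and $D(\cA_D)=D$. If $\cB$ is non-trivial, its first halving shows that $D(\cB)\ne\emptyset$. Hence $\cB\mapsto\cA_{D(\cB)}$ is a homotopy equivalence from $(v,w)$ onto
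\[
\{\cA_D\mid\emptyset\ne D\subseteq D(\cA),\ \cA_D\ne\cA\}.
\]
If $d=\infty$, this poset has the maximum $\cA_{D(\cA)}$. Otherwise it is the poset of non-empty proper subsets of a $d$-element set. In that case, if the $i$th cube is cut in $d_i$ directions, then $\rk w-\rk v=\sum_i(2^{d_i}-1)<2^d$.
\end{proof}

\subsection{Truncations}

For faithful actions, high connectivity of the truncated Stein complex is proved in \cite[Section~7]{BZ}. We give a direct argument, in a generality that also covers Section~\ref{sec:example}.

\begin{definition}[Subdivision poset]
Fix $q\ge2$ and a set $\cX$. Suppose given a set of \emph{cells}, each with a non-empty \emph{image} in $\cX$. Suppose each cell has some designated \emph{splittings}, which are sets of $q$ cells whose images partition its image. Let $P$ consist of the finite sets of cells whose images partition $\cX$. Put $v\le w$ if $w$ arises from $v$ by successively replacing cells with splittings of them. We call $P$ a \emph{subdivision poset} if any $q$ cells of any $w\in P$ form a splitting of some cell. Write $P_m=\{v\in P\mid|v|\le m\}$.
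\end{definition}

The poset for $SV_G$ is a subdivision poset, with $q=2$ and $|v|=\rk v$. The cells of $[h]$ are the labeled restrictions of $h^{-1}$ to the cubes, each taken up to precomposition with $G=\cG(1)$. A cell is split by restricting it to the two halves of the cube in some direction. Any two cells of $[h]$ form a splitting, as one sees from $[f_\cA^{-1}h]$ for a single halving $\cA$ with suitably ordered blocks.

\begin{cit}[{\cite[Proposition~7.6]{Quillen}, \cite[Theorem~2]{Bjorner}}]\label{cit:fiber}
Let $p\colon Z\to L$ be an order-preserving map and $k\ge0$. If each $p^{-1}(L_{\le v})$ is $k$-connected, then $p$ induces bijections on $\pi_j$ for $j\le k$.
\end{cit}

\begin{proposition}\label{prop:truncation}
Let $P$ be a directed subdivision poset and $k\ge0$. Suppose there is $N\ge q$ such that $(v,w)$ is $k$-connected whenever $v<w$ and $|w|-|v|\ge N$. Then $P_m$ is $k$-connected for all $m\ge2N+2q(k+2)$.
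\end{proposition}

\begin{proof}
The contractible poset $P$ is built from $P_m$ by coning off the posets $P_{<w}$, in order of increasing $|w|$. So it suffices to fix $w$ with $|w|\ge2N+2q(k+2)$ and show that $P_{<w}$ is $k$-connected.

\emph{Matchings.} A \emph{merge} is a cell that has a splitting contained in $w$. This splitting is determined by the image of the merge. For $A\subseteq w$, let $K(A)$ be the complex whose simplices are the sets of merges with pairwise disjoint splittings contained in $A$. We claim that $K(A)$ is $j$-connected if $|A|\ge2q(j+2)$.

This is clear for $j=-1$. For $j\ge0$, fix a merge $c$ with splitting $\{a_1,\dots,a_q\}\subseteq A$, and start from the cone $c*K(A\setminus\{a_1,\dots,a_q\})$. For $i=1,\dots,q$ in turn, add the merges other than $c$ whose splittings contain $a_i$ but none of $a_{i+1},\dots,a_q$. The merges added at one stage are pairwise non-adjacent. One with splitting $A'$ is attached along $K(A\setminus(A'\cup\{a_i,\dots,a_q\}))$, which is $(j-1)$-connected by induction. This proves the claim.

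Performing the merges in a simplex of $K(A)$ gives an element of $P_{<w}$. These elements form a subposet $M(A)$, opposite to the face poset of $K(A)$.

\emph{Supports.} For $v\le w$, call $w\setminus v$ the \emph{support} of $v$. It shrinks as $v$ increases. Each cell of $v\setminus w$ is subdivided into at least two cells of $w\setminus v$, so the support has at most $2(|w|-|v|)$ elements. If $u,v<w$ have disjoint supports, put
\[
u\wedge v=(u\setminus w)\cup(v\setminus w)\cup(u\cap v\cap w).
\]
Splittings in disjoint regions can be performed independently. So $u\wedge v$ is an element of $P$ below both $u$ and $v$, and it is order-preserving in each variable.

\emph{Conclusion.} Let $L=\{v<w\mid|w|-|v|<N\}$. Adding the other elements $v$ of $P_{<w}$, in order of decreasing size, cones off the $k$-connected posets $(v,w)$. So $L\hookrightarrow P_{<w}$ is bijective on $\pi_j$ for $j\le k$.

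Let $Z\subseteq L\times M(w)$ consist of the pairs with disjoint supports, and let $p\colon Z\to L$ be the projection. The map $(v',u)\mapsto(v,u)$ shows that $p^{-1}(L_{\le v})\simeq M(v\cap w)$. This is $k$-connected, since $|v\cap w|\ge|w|-2N$. By Citation~\ref{cit:fiber}, the composite $Z\to L\to P_{<w}$ is bijective on $\pi_j$ for $j\le k$. On the other hand, $v\ge u\wedge v\le u$ shows that this composite is homotopic to the second projection, which factors through the $k$-connected poset $M(w)$. Hence $P_{<w}$ is $k$-connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Necessity is Proposition~\ref{prop:necessary}. Suppose the action is of type [HA$_n$] over $R$. By Lemmas~\ref{lem:directed} and~\ref{lem:intervals}, Proposition~\ref{prop:truncation} applies with $k=n-1$ and $N=2^{n+1}$. So we can choose $m$ with $P_m$ $(n-1)$-connected. We check the hypotheses of Proposition~\ref{prop:criterion} for $SV_G$ acting on $P_m$.

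Condition (i) is Lemma~\ref{lem:intervals}. The orbits of pairs $v\le w$ of weight $d\le n$ with $\rk v=r$ correspond to certain $\cG(r)$-orbits of $d$-element sets
\[
D=\bigsqcup_{i=1}^r\{i\}\times T_i\subseteq\{1,\dots,r\}\times S.
\]
There are finitely many of these, since $r\le m$ and $|T_i|\le n$. This is (ii). The stabilizer of $D$ contains $G_{T_1}\times\dots\times G_{T_r}$ with finite index. Each factor is of type $\FP_{n-d}(R)$ because $|T_i|\le d$, which gives (iii).

Hence $SV_G$ is of type $\FP_n(R)$. If $n\ge2$ and $G$ is finitely presented, then so is each $\cG(r)$, and therefore so is $SV_G$. For $R=\Z$ this gives type $\F_n$.
\end{proof}

%-------------------------------------------------
\section{An action with infinitely presented stabilizers}\label{sec:example}

The group in Theorem~\ref{thm:example} is a R\"over--Nekrashevych group. Such groups were used to separate finiteness properties in \cite{SWZ,LISW}, by transferring bad finiteness properties from a self-similar group $\Lambda$. We arrange instead that the point stabilizers inherit the failure of $\Lambda$ to be finitely presented, while the whole group does not.

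By Bestvina and Brady \cite{BB}, there is a finitely generated right-angled Artin group $A=B\rtimes\Z$ with $B$ of type $\FP_\infty$ and not finitely presented. Embed $A$ in some $\GL_k(\Z)$ \cite{HW}, and put $\Lambda=\Z^k\rtimes B$. Then $\Lambda$ is of type $\FP_\infty$ and not finitely presented. It has an automorphism $\theta$ for which $\Lambda\rtimes_\theta\Z=\Z^k\rtimes A$ is finitely presented.

Let $X_0=\{0,1\}^k$, and identify $X_0^\N$ with the $2$-adic module $\Z_2^k$. The affine action of $\Lambda$ is faithful and self-similar \cite{BS}. Indeed, if $\lambda(\xi)=b\xi+c$ and $x\in X_0$, write $bx+c=x'+2c'$ with $x'\in X_0$. Then $\lambda(x\xi)=x'\lambda'(\xi)$, where $\lambda'(\xi)=b\xi+c'$. Now enlarge the alphabet to $X=X_0\sqcup\{\ee,\pp,\mm\}$. Keep the recursion on $X_0$, and set
\[
\lambda(\ee\xi)=\ee\,\lambda(\xi),\qquad\lambda(\pp\xi)=\pp\,\theta(\lambda)(\xi),\qquad\lambda(\mm\xi)=\mm\,\theta^{-1}(\lambda)(\xi).
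\]
These rules give a homomorphism $\Lambda\to\Lambda^X\rtimes\Sym(X)$, so they define a self-similar action on $\cX=X^\N$. It is faithful, since it is faithful on $X_0^\N$. (The letter $\ee$ makes it persistent in the sense of \cite{SWZ}.) Put $q=|X|$.

A \emph{cone} is a set $u\cX$ with $u\in X^*$. Call an injective map \emph{admissible} if its domain is a finite union of cones, on each of which it has the form $u\xi\mapsto u'\lambda(\xi)$ with $\lambda\in\Lambda$. For a non-empty clopen $D\subseteq\cX$, let $G(D)$ be the group of admissible bijections of $D$. We view it as a subgroup of $G=G(\cX)$. Let $\Lambda_u\le G(u\cX)$ be the copy of $\Lambda$ acting by $u\xi\mapsto u\lambda(\xi)$.

The first lemma is standard; compare \cite[Section~4]{SWZ}.

\begin{lemma}\label{lem:RN}
Each $G(D)$ is of type $\FP_\infty$. Moreover, $G$ is obtained from a free product of finitely many of the subgroups $\Lambda_u$ by adding finitely many generators and relations.
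\end{lemma}

\begin{proof}
Take as cells the admissible maps $\epsilon\colon\cX\to D$, up to precomposition with $\Lambda$. Give $\epsilon$ the single splitting $\{\xi\mapsto\epsilon(x\xi)\}_{x\in X}$, which is well defined by self-similarity. This gives a subdivision poset $P$. After enough splittings all cells have the form $\xi\mapsto u\xi$, and two partitions into cones have a common refinement. So $P$ is directed.

For $v<w$, send $v'\in(v,w)$ to the result of splitting each cell of $v\setminus v'$ once in $v$. As in Lemma~\ref{lem:intervals}, this shows that $(v,w)$ is contractible unless $w$ arises by splitting some $d$ cells of $v$ once each. In that case $(v,w)$ is homotopy equivalent to a $(d-2)$-sphere, and $|w|-|v|=(q-1)d$. By Proposition~\ref{prop:truncation}, the connectivity of $P_m$ tends to infinity with $m$.

The group $G(D)$ is transitive on the elements of each size $r$, with stabilizers isomorphic to $\Lambda^r\rtimes\Sigma_r$. Only finitely many elements of $P_m$ lie above a given one. So the action on $|P_m|$ is cocompact, and each simplex stabilizer has finite index in a vertex stabilizer. Proposition~\ref{prop:criterion}, with all weights zero, gives type $\FP_\infty$.

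Now let $D=\cX$, and take $P_m$ simply connected. The edge stabilizers are finitely generated. So by \cite{BrownPres}, $G$ is obtained from the free product of representative vertex stabilizers by adding finitely many generators and relations. By directedness all sizes in $P$ are $1$ modulo $q-1$, so we may take the representatives to be partitions into cones. Their stabilizers are the groups $(\Lambda_{u_1}\times\dots\times\Lambda_{u_r})\rtimes\Sigma_r$. Since $\Lambda$ is finitely generated, each arises from $\Lambda_{u_1}*\dots*\Lambda_{u_r}$ by adding finitely many generators and relations.
\end{proof}

We will use the following familiar fact. Suppose $u_1\cX,\dots,u_l\cX$ are disjoint and do not cover $\cX$, and likewise for $u'_1\cX,\dots,u'_l\cX$. Then the maps $u_i\xi\mapsto u'_i\xi$ extend to an element of $G$. Indeed, the numbers of cones in the two complements agree modulo $q-1$, so they can be made equal by splitting.

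\begin{proposition}\label{prop:Gfp}
The group $G$ is finitely presented.
\end{proposition}

\begin{proof}
Write the finitely generated group $G$ as the direct limit of a sequence of surjections $G_1\to G_2\to\cdots$ of finitely presented groups. Say that a homomorphism to $G$ \emph{lifts} if it factors through some $G_i\to G$, and that a subgroup lifts if its inclusion does. Any finite set of relations that holds in $G$ holds in some $G_i$. In particular, homomorphisms from finitely presented groups lift.

If every $\Lambda_u$ lifts, then $\id_G$ lifts by Lemma~\ref{lem:RN}. Then $G$ is a retract of some $G_i$, and so is finitely presented. The $\Lambda_u$ with $u$ non-empty are all conjugate. If they lift, then so does $(\prod_{x\in X}\Lambda_x)\rtimes\Sym(X)$, which contains $\Lambda_\varnothing$. So it suffices to show that $\Lambda_\pp$ lifts.

Let $\omega(\lambda)\in G$ act trivially on $\ee\cX$ and as $\lambda$ elsewhere. Let $y\in G$ act trivially on $\ee\cX$, and elsewhere by the prefix replacements
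\[
x\mapsto\mm x,\qquad\pp x\mapsto x,\qquad\mm\mapsto\mm\mm,\qquad\pp\pp\mapsto\pp,\qquad\pp\ee\mapsto\mm\pp,\qquad\pp\mm\mapsto\mm\ee,
\]
where $x$ ranges over $X_0$. The cones on either side partition $\cX\setminus\ee\cX$. For $u\in\{\ee,\pp,\mm\}^*$ we have $\lambda(u\xi)=u\,\theta^j(\lambda)(\xi)$, where $j$ is the number of $\pp$'s in $u$ minus the number of $\mm$'s. Each rule replaces such a prefix, possibly empty, by one with $j$ lowered by one. Therefore
\[
y\,\omega(\lambda)\,y^{-1}=\omega(\theta(\lambda)).
\]
So $\omega$ extends to the finitely presented group $\Lambda\rtimes_\theta\Z$, and hence has a lift $\tilde\omega\colon\Lambda\to G_i$.

Write $\omega(\lambda)=\alpha(\lambda)\beta(\lambda)$, with $\alpha(\lambda)$ supported on $\pp\cX$ and $\beta(\lambda)$ supported off it. Then $\alpha$ is an isomorphism onto $\Lambda_\pp$. Write $\Lambda=F/K$ with $F$ free of finite rank, and lift $\alpha,\beta$ to homomorphisms $\tilde\alpha,\tilde\beta\colon F\to G_i$. After increasing $i$, their images commute and their pointwise product is $\tilde\omega$ composed with $F\to\Lambda$. For $r\in K$ we get $\tilde\alpha(r)=\tilde\beta(r)^{-1}$, which commutes with $\tilde\alpha(F)$. Thus $\tilde\alpha$ kills $[F,K]$. Since $\Lambda$ is of type $\FP_2$, the group $K/[F,K]$ is finitely generated. After increasing $i$ again, $\tilde\alpha$ kills $K$. So $\Lambda_\pp$ lifts.
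\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
By Lemma~\ref{lem:RN} and Proposition~\ref{prop:Gfp}, $G$ is of type $\F_\infty$. Let $S=\{u\ee^\infty\mid u\in X^*\}$. This set is $G$-invariant because $\Lambda$ fixes $\ee^\infty$. The action is faithful because $S$ is dense, and highly transitive by the fact preceding Proposition~\ref{prop:Gfp}.

Let $T=\{u_1\ee^\infty,\dots,u_l\ee^\infty\}$ with $l\ge1$. Choose the $u_i$ so that the cones $u_i\cX$ are disjoint and have non-empty complement $D$. Near $u_i\ee^\infty$, an element of $G_T$ has the form $u_i\ee^a\xi\mapsto u_i\ee^b\lambda(\xi)$. Increasing $a$ changes neither $b-a$ nor $\lambda$, so we obtain a homomorphism
\[
G_T\longrightarrow(\Z\times\Lambda)^l.
\]
Its first $\Lambda$-coordinate gives a retraction of $G_T$ onto $\Lambda_{u_1}$. So $G_T$ is not finitely presented.

To prove type $\FP_\infty$, we use ascending HNN extensions, as is done for point stabilizers in Thompson groups in \cite{BHM}. The subgroup $H=\Lambda_{u_1}\times\dots\times\Lambda_{u_l}\times G(D)$ of $G_T$ is of type $\FP_\infty$ by Lemma~\ref{lem:RN}. Choose disjoint cones $D_1,\dots,D_l\subseteq D$. Define $z_i\in G(u_i\cX\cup D_i)$ by $u_i\xi\mapsto u_i\ee\xi$, and by sending the $q$ maximal proper subcones of $D_i$ to $D_i$ and the $q-1$ cones $u_ix\cX$ with $x\ne\ee$. The $z_i$ commute, and $z_i^{-1}Hz_i\le H$.

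Put $H_i=\langle H,z_1,\dots,z_i\rangle$. Then $z_i^{-1}H_{i-1}z_i\le H_{i-1}$, and the $i$th $\Z$-coordinate kills $H_{i-1}$ and sends $z_i$ to $1$. So $H_i$ is an ascending HNN extension of $H_{i-1}$, and by induction it is of type $\FP_\infty$. Any element of $G_T$ can be multiplied by powers of the $z_i$ to make its $\Z$-coordinates vanish. A large power of $z_1\cdots z_l$ then conjugates it into $H$. Thus $G_T=H_l$ is of type $\FP_\infty$.

By Theorem~\ref{thm:main}, $SV_G$ is of type $\F_\infty$. Type [A$_n$] fails for $n\ge3$, since the point stabilizers are not of type $\F_2$.
\end{proof}

%-------------------------------------------------
\section{Application to homological Boone--Higman embeddings}\label{sec:bh}

Theorem~\ref{thm:embed} will follow from Theorem~\ref{thm:main} and the next result.

\begin{proposition}\label{prop:action}
Every countable group embeds in a group $E$ with a faithful, highly transitive action on a countably infinite set $S$, such that $E_T$ is of type $\FP_\infty$ for every finite $T\subseteq S$, including $T=\emptyset$.
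\end{proposition}

Three ideas in the proof come from \cite{OAI}: killing homology in an ascending HNN extension by means of commuting homomorphisms, playing the primes $2$ and $3$ against each other, and acting on a direct limit. What we add is a permutation model in which a finitely generated base group can be found with no computability hypothesis.

\subsection{Null endomorphisms}

If homomorphisms $\alpha,\beta\colon H\to H'$ have commuting images, write $\alpha\cdot\beta$ for their pointwise product. For a set $\mathcal H$ of homomorphisms $H\to H'$, let $\mathcal M(\mathcal H)$ be the abelian group with generators $[\alpha]$ for $\alpha\in\mathcal H$, and relations $[\alpha\cdot\beta]=[\alpha]+[\beta]$ whenever $\alpha$ and $\beta$ have commuting images and all three maps lie in $\mathcal H$. Call $\phi$ \emph{null in $\mathcal H$} if $[\phi]=0$. It is then null in a finite subset of $\mathcal H$.

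The following is a version of \cite[Theorem~2.2]{OAI} for finitely generated groups, with essentially the same proof. The K\"unneth argument goes back to \cite{BDH}.

\begin{lemma}\label{lem:hnn}
Let $H$ be finitely generated, and let $\phi$ be an injective endomorphism of $H$ that is null in some set $\mathcal H$ of endomorphisms. Then $E=\langle H,t\mid tht^{-1}=\phi(h)\rangle$ is of type $\FP_\infty$.
\end{lemma}

\begin{proof}
We may assume that $\mathcal H$ is finite. Use integral coefficients, and write $Y_r=Y_r(H)$ for $r\ge1$. These are connected, and based at $1$. Say that $\phi^a$ \emph{kills degree $j$} if for each $r$ there is $r'$ such that it induces the zero map $H_j(Y_r)\to H_j(Y_{r'})$. We claim that each degree $j\ge1$ is killed by some power of $\phi$.

Suppose inductively that $\phi^a$ kills all degrees $0<i<j$. Let $\Delta,i_1,i_2\colon Y_r\to Y_r\times Y_r$ be the diagonal and the two inclusions. For $z\in H_j(Y_r)$, the class $\Delta_*z-i_{1*}z-i_{2*}z$ lies in the common kernel of the two projections. This kernel is naturally $\widetilde H_j(Y_r\wedge Y_r)$. By the K\"unneth theorem, it is naturally an extension whose two ends are sums of tensor and torsion products of groups $H_i(Y_r)$ with $0<i<j$. The map $\phi^a$ kills both ends, so $\phi^{2a}$ kills the extension. Hence there is $r'$, independent of $z$, such that $z'=\phi^{2a}_*z\in H_j(Y_{r'})$ satisfies $\Delta_*z'=i_{1*}z'+i_{2*}z'$.

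For commuting $\alpha,\beta\in\mathcal H$, apply the homomorphism $(h,h')\mapsto\alpha(h)\beta(h')$. This gives $(\alpha\cdot\beta)_*z'=\alpha_*z'+\beta_*z'$ in $H_j(Y_{r''})$, for some $r''$ depending only on $r'$ and $\mathcal H$. So $[\alpha]\mapsto\alpha_*z'$ is a homomorphism on $\mathcal M(\mathcal H)$, and $\phi_*z'=0$. Thus $\phi^{2a+1}$ kills degree $j$, proving the claim.

Let $\Pi=\prod_I\Z E$. As in \eqref{eq:rips}, we have $H_j(H;\Pi)=\varinjlim_r\prod_I\big(\Z E\otimes_{\Z H}H_j(Y_r)\big)$. The HNN extension gives an exact sequence
\[
H_j(H;\Pi)\xrightarrow{1-\Theta}H_j(H;\Pi)\to H_j(E;\Pi)\to H_{j-1}(H;\Pi)\xrightarrow{1-\Theta}H_{j-1}(H;\Pi),
\]
where $\Theta(e\otimes z)=et^{-1}\otimes\phi_*z$ in each coordinate. In positive degrees $\Theta$ is nilpotent by the claim, so $1-\Theta$ is bijective. In degree zero, $1-\Theta$ is a product of copies of the boundary map $\Z[E/H]\to\Z[E/H]$ of the Bass--Serre tree, so it is injective. Hence $H_j(E;\Pi)=0$ for all $j\ge1$, and Citation~\ref{cit:BE} applies.
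\end{proof}

Let $J$ be a countably infinite set with a base point $0$. For a set $\Omega$, let $\Omega^\sharp$ be the set of finitely supported functions $f=(f_1,f_2,f_3,f_4)\colon\Omega\to J^4$. Define $\alpha_i\colon\Sym(\Omega)\to\Sym(\Omega^\sharp)$ by letting $\alpha_i(h)$ replace $f_i$ with $f_i\circ h^{-1}$, leaving the other components alone. The group $Q$ of base-point-preserving permutations of $J^4$ acts on $\Omega^\sharp$ by postcomposition, preserving supports.

The next lemma adapts \cite[Lemma~2.1]{OAI}. Product decompositions of a set (compare \cite{Harding}) take the place of idempotents.

\begin{lemma}\label{lem:null}
The homomorphism $\alpha_1$ is null in the set $\mathcal H$ of its $Q$-conjugates.
\end{lemma}

\begin{proof}
Let $\sigma\in Q$ be a product $J\times J\times J^2\to J^2\times J\times J$ of three pointed bijections. It conjugates $\alpha_1$ to $\alpha_1\cdot\alpha_2$, and $\alpha_2$ to $\alpha_3$. Using coordinate permutations too, we see that $\mathcal H$ contains all $\alpha_i$ and all $\alpha_i\cdot\alpha_j$ with $i\ne j$. Put $a_i=[\alpha_i]$. The group $Q$ acts on $\mathcal M(\mathcal H)$. An element that involves only the coordinates $i$ and $j$ fixes $a_i+a_j$, and fixes $a_l$ for $l\ne i,j$.

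Let $p$ be prime, and make $J$ an $\mathbb F_p$-vector space with zero element $0$. The elementary matrices $e_{ij}$ then lie in $Q$. Put
\[
b=(e_{12}-1)a_1=-(e_{12}-1)a_2.
\]
Both $e_{32}$ and $e_{13}$ commute with $e_{12}$. The first fixes $a_1$ and the second fixes $a_2$, so both fix $b$. Hence so does their commutator $e_{12}$. It follows that $pb=(e_{12}^p-1)a_1=0$. So $e_{12}$ fixes $pa_1$ and $pa_2$, and by symmetry so does $e_{21}$. The element $e_{12}e_{21}^{-1}e_{12}$ swaps the first two coordinates up to sign, so it conjugates $\alpha_1$ to $\alpha_2$. Therefore $pa_1=pa_2$.

Taking $p=2$ and $p=3$ gives $a_1=a_2$, and likewise $a_2=a_3$. Applying $\sigma$ to $a_1=a_2$ gives $a_1+a_2=a_3$. So $a_1=0$.
\end{proof}

\subsection{A finitely generated invariant subgroup}

Identify each finitely supported function with its graph over its support, so that $\Omega\mapsto\Omega^\sharp$ respects inclusions. Start with a countably infinite set $\Omega_0$ of formal symbols. Put $\Omega_{i+1}=\Omega_0\sqcup\Omega_i^\sharp$, and let $\Omega$ be the increasing union of the $\Omega_i$. Then $\Omega$ is countable and
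\[
\Omega=\Omega_0\sqcup\Omega^\sharp.
\]
We extend permutations of subsets by the identity. In this way $Q\le\Sym(\Omega)$, and $\phi=\alpha_1$ is an injective endomorphism of $\Sym(\Omega)$.

\begin{lemma}\label{lem:invariant}
Every finite set $F\subseteq\Sym(\Omega)$ lies in a finitely generated subgroup $H$ with $\phi(H)\le H$.
\end{lemma}

\begin{proof}
For $g\in\Sym(\Omega_0)$, define a permutation $\hat g$ of each $\Omega_i$ recursively. It acts as $g$ on $\Omega_0$, and as $\alpha_1(\hat g|_{\Omega_i})$ on $\Omega_i^\sharp$. These definitions are compatible, and give a homomorphism $g\mapsto\hat g$ to $\Sym(\Omega)$ with $\hat g=g\,\phi(\hat g)$.

Split $\Omega_0=U\sqcup U'$ into two infinite sets. Let $c$ be an involution that fixes $U$ pointwise and swaps $U'$ with $\Omega^\sharp$. Comparing supports gives
\begin{equation}\label{eq:commutator}
[\hat g,\,c\hat hc]=[g,h]\qquad\text{for all }g,h\in\Sym(U).
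\end{equation}

We use two classical facts. First, if $U_1\cup U_2=\Omega$ and $U_1\cap U_2$ is infinite, then $\Sym(U_1)$ and $\Sym(U_2)$ generate $\Sym(\Omega)$ \cite{DNT}. Taking $U_1,U_2$ to be translates of $U$, we get a finite set $C\ni c$ with $\langle\Sym(U),C\rangle=\Sym(\Omega)$. Second, proper normal subgroups of $\Sym(U)$ consist of finitely supported permutations \cite{SU}. So $\Sym(U)$ is generated by its subgroups isomorphic to $A_5$, and each of its finite subsets lies in a finitely generated perfect subgroup.

We can therefore choose a finitely generated perfect group $L\le\Sym(U)$ with $F\cup\phi(C)\subseteq\langle L,C\rangle$. Put $H=\langle\hat L,C\rangle$. By \eqref{eq:commutator}, $H$ contains $[L,L]=L$. So it contains $F$ and $\phi(C)$, and also $\phi(\hat g)=g^{-1}\hat g$ for each $g\in L$.
\end{proof}

Write $\Symfin(\Omega)$ for the group of finitely supported permutations.

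\begin{lemma}\label{lem:fgstab}
If $\Symfin(\Omega)\le H\le\Sym(\Omega)$ and $H$ is finitely generated, then $H_T$ is finitely generated for each finite $T\subseteq\Omega$.
\end{lemma}

\begin{proof}
Multiply each generator of $H$ by a finitely supported permutation, so that it fixes $T$ pointwise. This gives a finite set $Z$ with $H_T=\Symfin(\Omega\setminus T)\langle Z\rangle$. The Schreier graph of $Z$ on $\Omega$ differs from a connected graph in finitely many edges, so $\langle Z\rangle$ has finitely many orbits. Let $O\subseteq\Omega\setminus T$ be a finite set containing a representative of each orbit outside $T$, together with its images under $Z^{\pm1}$. The transpositions in $\langle Z,\Sym(O)\rangle$ form a connected graph on $\Omega\setminus T$, so they generate $\Symfin(\Omega\setminus T)$. Hence $H_T=\langle Z,\Sym(O)\rangle$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:action}]
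The given group embeds in a finitely generated group \cite{HNN}, which we view inside $\Sym(\Omega)$. Also, $\Symfin(\Omega)$ lies in a group generated by a transposition and an infinite cycle. By Lemma~\ref{lem:null}, $\phi$ is null in the set of its conjugates by some finite set $Q_0\subseteq Q$ containing $1$. Lemma~\ref{lem:invariant} now gives a finitely generated, $\phi$-invariant group $H$ that contains the given group, $\Symfin(\Omega)$ and $Q_0$. Let $E=\langle H,t\mid tht^{-1}=\phi(h)\rangle$.

Fix $j\in J\setminus\{0\}$. For $x\in\Omega$, let $\iota(x)\in\Omega^\sharp$ be the function supported at $x$ with value $(j,0,0,0)$. Then $\iota\colon\Omega\to\Omega$ is injective and not surjective, and $\iota h=\phi(h)\iota$. Let $S$ be the direct limit of $\Omega\xrightarrow{\iota}\Omega\xrightarrow{\iota}\cdots$, and identify $\Omega$ with the first term. Then $\iota$ extends to a bijection $t$ of $S$, with $S=\bigcup_{a\ge0}t^{-a}\Omega$. Letting $h\in H$ act on $t^{-a}\Omega$ as $t^{-a}\phi^a(h)t^a$ defines an action of $E$ on $S$.

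Every element of $E$ has the form $t^{-a}ht^b$ with $a,b\ge0$ and $h\in H$. If it acts trivially, then $h$ acts as $t^{a-b}$. Since $h\Omega=\Omega$ and $t\Omega\subsetneq\Omega$, this forces $a=b$ and $h=1$. So the action is faithful. A power of $t$ moves any finite set into $\Omega$, and $H$ contains $\Symfin(\Omega)$. So the action is highly transitive, and it suffices to consider $E_T$ for $T\subseteq\Omega$.

Choose $u\in\Symfin(\Omega)$ with $u\iota(x)=x$ for all $x\in T$. Put $t'=ut$ and $\phi'(h)=u\phi(h)u^{-1}$. Then $E$ is also the ascending HNN extension of $H$ along $\phi'$, with stable letter $t'$. As $t'$ fixes $T$ pointwise, $(t')^{-a}h(t')^b$ lies in $E_T$ exactly when $h\in H_T$. So $E_T$ is the ascending HNN extension of $H_T$ along $\phi'$.

For $k\in Q_0$ and $h\in H_T$, the element $k\phi(h)k^{-1}\in H$ fixes every function supported in $T$. In particular it fixes $\iota(T)$ pointwise. So each map $h\mapsto uk\phi(h)k^{-1}u^{-1}$ is an endomorphism of $H_T$. The relations showing that $\phi$ is null survive restriction to $H_T$ and conjugation by $u$, so $\phi'|_{H_T}$ is null in this set of endomorphisms. By Lemmas~\ref{lem:fgstab} and~\ref{lem:hnn}, $E_T$ is of type $\FP_\infty$.
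\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:embed}]
The action in Proposition~\ref{prop:action} is of type [HA$_n$] over $\Z$ for every $n$, so $SV_E$ is of type $\FP_\infty$ by Theorem~\ref{thm:main}. It contains $E$, and since the action is faithful it is simple \cite[Theorem~3.4]{BZ}.
\end{proof}

\begin{thebibliography}{FMWZ13}

\bibitem[Alo94]{Alonso} J.~M. Alonso, \emph{Finiteness conditions on groups and quasi-isometries}, J. Pure Appl. Algebra 95 (1994).

\bibitem[BCK15]{BCK} L.~Bartholdi, Y.~de Cornulier and D.~H. Kochloukova, \emph{Homological finiteness properties of wreath products}, Q. J. Math. 66 (2015).

\bibitem[BM26]{BM} L.~Bartholdi and R.~Mikhailov, \emph{Every countable group embeds in a group of type $\FP_n$}, arXiv:2609.37562.

\bibitem[BDH80]{BDH} G.~Baumslag, E.~Dyer and A.~Heller, \emph{The topology of discrete groups}, J. Pure Appl. Algebra 16 (1980).

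\bibitem[BHM24]{BHM} J.~Belk, J.~Hyde and F.~Matucci, \emph{Finite germ extensions}, preprint, 2024.

\bibitem[BZ22]{BZ} J.~Belk and M.~C.~B. Zaremsky, \emph{Twisted Brin--Thompson groups}, Geom. Topol. 26 (2022).

\bibitem[BB97]{BB} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

\bibitem[BE74]{BE} R.~Bieri and B.~Eckmann, \emph{Finiteness properties of duality groups}, Comment. Math. Helv. 49 (1974).

\bibitem[Bj\"o03]{Bjorner} A.~Bj\"orner, \emph{Nerves, fibers and homotopy groups}, J. Combin. Theory Ser. A 102 (2003).

\bibitem[Bro82]{BrownBook} K.~S. Brown, \emph{Cohomology of groups}, Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem[Bro84]{BrownPres} K.~S. Brown, \emph{Presentations for groups acting on simply-connected complexes}, J. Pure Appl. Algebra 32 (1984).

\bibitem[Bro92]{BrownGeom} K.~S. Brown, \emph{The geometry of finitely presented infinite simple groups}, in Algorithms and classification in combinatorial group theory, Springer, 1992.

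\bibitem[BS98]{BS} A.~M. Brunner and S.~Sidki, \emph{The generation of $\GL(n,\Z)$ by finite state automata}, Internat. J. Algebra Comput. 8 (1998).

\bibitem[DNT86]{DNT} J.~D. Dixon, P.~M. Neumann and S.~Thomas, \emph{Subgroups of small index in infinite symmetric groups}, Bull. London Math. Soc. 18 (1986).

\bibitem[FMWZ13]{FMWZ} M.~G. Fluch, M.~Marschler, S.~Witzel and M.~C.~B. Zaremsky, \emph{The Brin--Thompson groups $sV$ are of type $\F_\infty$}, Pacific J. Math. 266 (2013).

\bibitem[FFWZ26]{FFWZ} F.~Fournier-Facio, X.~Wu and M.~C.~B. Zaremsky, \emph{Abstract twisted Brin--Thompson groups}, arXiv:2603.24687.

\bibitem[Har01]{Harding} J.~Harding, \emph{States on orthomodular posets of decompositions}, Internat. J. Theoret. Phys. 40 (2001).

\bibitem[HNN49]{HNN} G.~Higman, B.~H. Neumann and H.~Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. 24 (1949).

\bibitem[HW99]{HW} T.~Hsu and D.~T. Wise, \emph{On linear and residual properties of graph products}, Michigan Math. J. 46 (1999).

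\bibitem[Lea18]{Leary} I.~J. Leary, \emph{Subgroups of almost finitely presented groups}, Math. Ann. 372 (2018).

\bibitem[LISW25]{LISW} C.~Llosa Isenrich, E.~Schesler and X.~Wu, \emph{Infinitely presented simple groups separated by homological finiteness properties}, arXiv:2510.01952.

\bibitem[Ope26]{OAI} OpenAI, \emph{Simple $F_\infty$ overgroups of groups with decidable word problem}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Qui78]{Quillen} D.~Quillen, \emph{Homotopy properties of the poset of nontrivial $p$-subgroups of a group}, Adv. Math. 28 (1978).

\bibitem[SU33]{SU} J.~Schreier and S.~Ulam, \emph{\"Uber die Permutationsgruppe der nat\"urlichen Zahlenfolge}, Studia Math. 4 (1933).

\bibitem[SWZ19]{SWZ} R.~Skipper, S.~Witzel and M.~C.~B. Zaremsky, \emph{Simple groups separated by finiteness properties}, Invent. Math. 215 (2019).

\bibitem[Zar24]{Zar} M.~C.~B. Zaremsky, \emph{Finite presentability of twisted Brin--Thompson groups}, arXiv preprint, May 2024.

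\end{thebibliography}

\end{document}
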